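\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.6cm]{geometry}
\usepackage{enumitem}
\setenumerate[1]{label={\textnormal{(\arabic*)}},itemsep=0em,topsep=0.3em}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\HH}{\mathbf H}
\newcommand{\Prob}{\mathcal P}
\newcommand{\EE}{\mathbb E}
\newcommand{\iu}{\mathrm i}
\newcommand{\di}{\,\mathrm d}
\newcommand{\ee}{\varepsilon}
\newcommand{\mm}{\mathfrak m}
\newcommand{\at}{\mathfrak a}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

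\title{Free multiplicative convolution of two arbitrary measures\\ on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a closed formula, in terms of $S$-transforms, for the Brown measure of the product of two free self-adjoint operators. No positivity, symmetry or moment condition is imposed. Off the real axis the measure is a restriction of a rotation invariant law. The moduli of the two $S$-transforms give that law, and their arguments give the region to which it is restricted. The remaining mass lies on the real axis, and we compute its Mellin transform. Thus the multiplicativity of the $S$-transform and the Haagerup--Larsen formula for a product of symmetric variables are two cases of one identity. We apply the formula to obtain the limiting proportion and distribution of the real eigenvalues of a product of two indefinite Hermitian random matrices, an inversion formula for the $S$-transform, and convolution identities for stable laws with two arbitrary asymmetry parameters.
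\end{abstract}

\tableofcontents

\section{Introduction and statement of results}

Let $X$ and $Y$ be freely independent self-adjoint operators with distributions $\mu$ and $\nu$. When $Y\ge0$, the product $XY$ can be replaced by the self-adjoint operator $\sqrt YX\sqrt Y$, whose law is the free multiplicative convolution $\mu\boxtimes\nu$. The tool for computing it is Voiculescu's $S$-transform \cite{Voi87,BV93}. Arizmendi, Hasebe and Kitagawa \cite{AHK} recently defined this transform for general probability measures on $\RR$, and proved that it is multiplicative as soon as one of the two factors is positive.

If neither factor is positive, then $XY$ generally has nonreal spectrum, and its distribution has to be understood as its Brown measure \cite{Bro86,HS07}. This is the free model of an indefinite Hermitian pencil, or of a matrix that is self-adjoint for an indefinite inner product. The Brown measure is known when $\mu$ and $\nu$ are both symmetric, because $XY$ is then $R$-diagonal and the formula of Haagerup and Larsen applies \cite{HL00,HS07}. Further examples of Brown measures of free products appear in \cite{BL01}. For general distributions there are a numerical algorithm \cite{BSS18} and, in the physics literature, implicit matrix equations \cite{BJN11}. Gaussian models were treated by diagrammatic methods in \cite{GJJN03,FR22}. To our knowledge, no general formula was available.

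We show that the transforms of \cite{AHK} give such a formula for every pair of distributions. The results are stated in Sections \ref{sec:formula}--\ref{sec:stable}.

\subsection{Basic notations and transforms}

We write $\Prob(\RR)$ for the set of probability measures on $\RR$ and $\CC^\pm$ for the open upper and lower half-planes. A measure is \emph{nondegenerate} if it is not a point mass. For $\mu\in\Prob(\RR)$ put
\[
G_\mu(w)\coloneqq\int_\RR\frac{\di\mu(x)}{w-x},\qquad k_\mu(w)\coloneqq w-\frac1{G_\mu(w)},\qquad w\in\CC\setminus\RR .
\]
Throughout the paper, $s\in(0,1)$ and $c\in(0,\infty)$ are related by
\[
c=\frac{1-s}{s}.
\]
The \emph{$T$-transform} $T_\mu(-s)\in\CC^+\cup\RR$ is the Denjoy--Wolff point of the map $\zeta\mapsto k_\mu(-c\zeta)$ on $\CC^+$. This is the definition of \cite[Section 5]{AHK} after the substitution $w=-c\zeta$. The $S$-transform is $S_\mu=1/T_\mu$.

Operators are affiliated with a von Neumann algebra carrying a faithful normal tracial state $\tau$, and $\Delta(Z)\coloneqq\exp\tau(\log|Z|)$ is the Fuglede--Kadison determinant. Put $J(x)\coloneqq(1+x^2)^{-1/2}$. For $X,Y$ as above with $\mu,\nu\ne\delta_0$, the operator $J(X)(XY-z)J(Y)$ is bounded, and we define
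\begin{equation}\label{eq:def}
L(z)\coloneqq\log\Delta\bigl(J(X)(XY-z)J(Y)\bigr),\qquad \mu\boxtimes\nu\coloneqq\frac1{2\pi}\nabla^2L .
\end{equation}
The function $L$ is subharmonic \cite{Bro86}, and Proposition \ref{prop:det} shows that it is finite off $\RR$. So $\mu\boxtimes\nu$ is a positive measure on $\CC$. If $\log^+|x|$ is integrable for $\mu$ and $\nu$, then $L(z)$ and $\log\Delta(XY-z)$ differ by a constant, and $\mu\boxtimes\nu$ is the Brown measure of $XY$ in the sense of \cite{HS07}. The factors $J$ serve only to remove this moment condition.

\subsection{The convolution formula}\label{sec:formula}

Let $s_*\coloneqq1-\max\{\mu(\{0\}),\nu(\{0\})\}$. For $0<s<s_*$ the numbers $T_\mu(-s)$ and $T_\nu(-s)$ are nonzero. Denote their arguments by $\phi_\mu(s),\phi_\nu(s)\in[0,\pi]$, and set
\begin{gather*}
r(s)\coloneqq\frac{1-s}{s}\,\bigl|T_\mu(-s)T_\nu(-s)\bigr|,\\
\theta_+(s)\coloneqq|\pi-\phi_\mu(s)-\phi_\nu(s)|,\qquad
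\theta_-(s)\coloneqq|\phi_\mu(s)-\phi_\nu(s)| .
\end{gather*}

\begin{theorem}\label{thm:main}
Let $\mu,\nu\in\Prob(\RR)\setminus\{\delta_0\}$. Then $\mu\boxtimes\nu$ is a probability measure, it depends weakly continuously on $(\mu,\nu)$, and it is given as follows.
\begin{enumerate}
\item For every bounded Borel function $f$,
\begin{equation}\label{eq:complex}
\int_{\CC\setminus\RR}f\di(\mu\boxtimes\nu)=\frac1{2\pi}\int_0^{s_*}\!\!\int_{\theta_+(s)<|\theta|<\pi-\theta_-(s)}f\bigl(r(s)e^{\iu\theta}\bigr)\di\theta\di s .
\end{equation}
\item For either sign and every $y\in\RR$,
\begin{equation}\label{eq:mellin}
\int_{\{t\in\RR\,:\,\pm t>0\}}|t|^{\iu y}\di(\mu\boxtimes\nu)(t)=\int_0^{s_*}r(s)^{\iu y}\,\frac{\sinh(y\theta_\pm(s))}{\pi y}\di s ,
\end{equation}
where the fraction means $\theta_\pm(s)/\pi$ at $y=0$.
\item $(\mu\boxtimes\nu)(\{0\})=1-s_*$.
\end{enumerate}
\end{theorem}

The arcs in \eqref{eq:complex} end at the points $-cT_\mu(-s)T_\nu(-s)$ and $-cT_\mu(-s)\overline{T_\nu(-s)}$ and their conjugates. So the product of two general $T$-transforms traces a boundary curve of the nonreal part. Between the boundary curves the measure is locally rotation invariant, although $XY$ has no rotational symmetry in general.

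If $\mu$ and $\nu$ are symmetric, then $\phi_\mu=\phi_\nu=\pi/2$ and $\theta_\pm=0$, and \eqref{eq:complex} is the Haagerup--Larsen formula for $XY$. The case $\nu=\delta_1$ recovers a measure from its $T$-transform. For measures on the positive half-line, this formula is due to Haagerup and M\"oller \cite{HM13}.

\begin{corollary}\label{cor:inv}
For $\mu\in\Prob(\RR)\setminus\{\delta_0\}$ and $y\in\RR$,
\[
\int_{(0,\infty)}|t|^{\iu y}\di\mu(t)=\int_0^{1-\mu(\{0\})}\Bigl|\frac{1-s}{s}\,T_\mu(-s)\Bigr|^{\iu y}\,\frac{\sinh\bigl(y(\pi-\phi_\mu(s))\bigr)}{\pi y}\di s .
\]
The same holds on $(-\infty,0)$ with $\phi_\mu$ in place of $\pi-\phi_\mu$.
\end{corollary}

Suppose that $Y\ge0$, and let $\lambda$ be the law of $\sqrt YX\sqrt Y$. By \cite{AHK} we have $T_\nu\ge0$ and $T_\lambda=T_\mu T_\nu$. The pairs $(\mu,\nu)$ and $(\lambda,\delta_1)$ therefore have the same $s_*$, $r$ and $\theta_\pm$, so \eqref{eq:def} does extend the usual operation $\boxtimes$. Taking $f=1$ in \eqref{eq:complex} gives the next consequence.

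\begin{corollary}\label{cor:real}
For $\mu,\nu\in\Prob(\RR)\setminus\{\delta_0\}$,
\begin{equation}\label{eq:fraction}
(\mu\boxtimes\nu)(\RR)=1-\frac2\pi\int_0^{s_*}\min\{\phi_\mu,\ \phi_\nu,\ \pi-\phi_\mu,\ \pi-\phi_\nu\}\di s .
\end{equation}
In particular, $\mu\boxtimes\nu$ is carried by $\RR$ if and only if, for every $s$, at least one of $T_\mu(-s)$ and $T_\nu(-s)$ is real.
\end{corollary}

This can happen even when both factors are indefinite; see Example \ref{ex:real}.

\subsection{Regularity}

For nondegenerate $\mu,\nu$ and $t\in\RR\setminus\{0\}$, put $l_t(w)\coloneqq t/k_\nu(t/w)$. Let $w_t$ be the Denjoy--Wolff point of $l_t\circ k_\mu$ on $\CC^+$, let $w'_t$ be that of $k_\mu\circ l_t$ on $\CC^-$, and set
\[
m_0(t)\coloneqq\frac{w_t}{w_t-w'_t}.
\]
The value is $1$ if $w_t=\infty$ and $0$ if $w_t'=\infty$. Lemma \ref{lem:exc} shows that $m_0$ is well defined outside the finite set
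\[
E\coloneqq\{ab: ab\ne0,\ \mu(\{a\})+\nu(\{b\})\ge1\}.
\]
The following result describes the Lebesgue decomposition. For $Y\ge0$, compare \cite[Theorem 1.9]{AHK}.

\begin{theorem}\label{thm:reg}
Let $\mu,\nu\in\Prob(\RR)$ be nondegenerate.
\begin{enumerate}
\item The mass of $\mu\boxtimes\nu$ at $t\in\RR\setminus\{0\}$ is $\at(t)\coloneqq\max_{ab=t}\bigl(\mu(\{a\})+\nu(\{b\})-1\bigr)_+$.
\item On $\RR\setminus(E\cup\{0\})$, the measure $\mu\boxtimes\nu$ has the continuous density $|\Im m_0(t)|/(\pi|t|)$ with respect to $\mathrm dt$. This density is analytic where it is positive.
\item Unless $\mu$ and $\nu$ are both two-point measures, the measure \eqref{eq:complex} has the planar density $1/(2\pi r(s)|r'(s)|)$, which is positive and real analytic on the open set
\[
D^\circ\coloneqq\{r(s)e^{\iu\theta}:0<s<s_*,\ \theta_+(s)<|\theta|<\pi-\theta_-(s)\}.
\]
\end{enumerate}
\end{theorem}

\subsection{Real eigenvalues of products of Hermitian matrices}

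For an $N\times N$ matrix $Z$, let $\varrho[Z]$ be its normalized eigenvalue counting measure, and let $\varrho^\RR[Z]$ be the restriction of $\varrho[Z]$ to $\RR$. Weak convergence of $\varrho[Z]$ cannot distinguish real eigenvalues from nearly real ones. We prove that the part of $\mu\boxtimes\nu$ on $\RR\setminus\{0\}$ comes from eigenvalues that are exactly real.

\begin{theorem}\label{thm:matrix}
Let $A_N,B_N$ be deterministic $N\times N$ Hermitian matrices such that $\varrho[A_N]$ and $\varrho[B_N]$ converge weakly to nondegenerate measures $\mu$ and $\nu$.
\begin{enumerate}
\item Let $Z_N\coloneqq A_NU_NB_NU_N^*$, where $U_N$ is a Haar unitary matrix. Then, in probability, $\varrho[Z_N]\to\mu\boxtimes\nu$ weakly and $\varrho^\RR[Z_N]\to(\mu\boxtimes\nu)|_\RR$ vaguely on $\RR\setminus\{0\}$. If $\mu(\{0\})=\nu(\{0\})=0$, the proportion of real eigenvalues of $Z_N$ converges in probability to \eqref{eq:fraction}.
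\item Suppose instead that $(A_N,B_N)$ has bounded norms and converges in joint distribution to the free pair $(X,Y)$. Let $\Omega$ be the unbounded component of the complement of the support of the measure \eqref{eq:complex}. Then $\varrho[A_NB_N]\to\mu\boxtimes\nu$ vaguely on $\Omega$, and $\varrho^\RR[A_NB_N]\to(\mu\boxtimes\nu)|_\RR$ vaguely on $(\Omega\cap\RR)\setminus\{0\}$.
\end{enumerate}
\end{theorem}

Part (1) requires no bound on the norms, and part (2) requires no randomness. For a GUE matrix times a signature matrix, Feinberg and Riser \cite{FR22} derived the limiting spectrum by diagrammatic methods and reported numerical evidence of universality. Example \ref{ex:FR} proves their formulas for the nonreal part and for the proportion of real eigenvalues, together with universality of the real part.

\subsection{Boolean and free stable laws}\label{sec:stable}

Let $\mathbf f_{\alpha,\rho}$ and $\mathbf b_{\alpha,\rho}$ be the free and Boolean stable laws with index $\alpha$ and asymmetry $\rho$, normalized as in \cite{AHK}. In the identities of \cite[Theorem 1.7]{AHK}, one factor has asymmetry $1$. For indices at most $1$, we can now take both asymmetries arbitrary.

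\begin{corollary}\label{cor:stable}
Let $\alpha_1,\alpha_2\in(0,1]$, $\rho_1,\rho_2\in[0,1]$ and $1/\alpha\coloneqq1/\alpha_1+1/\alpha_2-1$. Put $\rho_+\coloneqq|\rho_1+\rho_2-1|$ and $\rho_-\coloneqq1-|\rho_1-\rho_2|$. Then $\mathbf f_{\alpha_1,\rho_1}\boxtimes\mathbf f_{\alpha_2,\rho_2}$ agrees with $\mathbf f_{\alpha,\rho_+}$ on $(0,\infty)$ and with $\mathbf f_{\alpha,\rho_-}$ on $(-\infty,0)$. Its remaining part is the image of $\mathrm ds\di\theta/2\pi$ under
\[
(s,\theta)\mapsto(1-s)s^{-1/\alpha}e^{\iu\theta},\qquad 0<s<1,\quad\pi\rho_+<|\theta|<\pi\rho_- .
\]
The same holds for the Boolean stable laws, with modulus $((1-s)/s)^{1/\alpha}$.
\end{corollary}

\subsection*{Outline of the paper}

Section \ref{sec:pre} recalls the facts that we use. Section \ref{sec:cont} proves continuity of $\boxtimes$ by means of the matrix model, which reduces Theorem \ref{thm:main} to finitely supported measures. Section \ref{sec:main} contains the main computation. There the subordination equations become a fixed point problem in hyperbolic three-space, which separates into the two equations defining $T_\mu$ and $T_\nu$. Sections \ref{sec:reg} and \ref{sec:matrix} identify the real part of $\mu\boxtimes\nu$ with the variation of an inertia index and prove Theorems \ref{thm:reg} and \ref{thm:matrix}. Section \ref{sec:ex} treats stable laws and two further examples.

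\section{Preliminaries}\label{sec:pre}

\subsection{Denjoy--Wolff points and the $T$-transform}\label{sec:DW}

We use the following facts; see \cite[Chapter 1]{BCD20}. An analytic self-map $f\ne\mathrm{id}$ of a half-plane has a unique Denjoy--Wolff point (DW-point). If it is an interior point, then it is a fixed point, the multiplier $\kappa$ there satisfies $|\kappa|\le1$ and $\kappa\ne1$, and $|\kappa|<1$ unless $f$ is an automorphism. Otherwise it is the unique boundary point whose horodiscs are invariant under $f$, or equivalently the unique boundary fixed point with angular derivative at most $1$. The DW-point of a constant map is its value, which may lie on the boundary.

Angular derivatives obey the chain rule: $f\circ g$ has a finite angular derivative at $a$ if and only if $g$ has one at $a$ and $f$ has one at the boundary point $g(a)$, and then they multiply. By Heins' theorem \cite{Hei41} (see also \cite[Section 2.4]{AHK}), if $f_n\to f\ne\mathrm{id}$ pointwise, then the DW-points converge in the Riemann sphere.

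For nondegenerate $\mu$, the function $k_\mu$ maps $\CC^\pm$ into $\CC^\mp$. It is a M\"obius map exactly when $\mu$ is a two-point measure. As nontangential limits,
\begin{equation}\label{eq:kboundary}
\lim_{w\to\infty}\frac{k_\mu(w)}{w}=0,\qquad
\lim_{w\to a}\frac{k_\mu(w)-a}{w-a}=1-\frac1{\mu(\{a\})}\quad(a\in\RR),
\end{equation}
where the second limit is infinite if $a$ is not an atom. If $\nu(\{0\})=0$ and $\check\nu$ denotes the law of $Y^{-1}$, a direct calculation gives
\begin{equation}\label{eq:kinv}
k_{\check\nu}(w)=1/k_\nu(1/w).
\end{equation}
In this case $l_t$ is the function $k$ associated with the law of $tY^{-1}$.

\begin{proposition}[{\cite[Theorem 1.1 and Section 5]{AHK}}]\label{prop:T}
The number $T_\mu(-s)$ is finite, continuous in $s\in(0,1)$, and weakly continuous in $\mu$. It is nonzero if and only if $s<1-\mu(\{0\})$.
\end{proposition}

\subsection{Operator-valued subordination}

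\begin{theorem}[{\cite{Voi00}, \cite[Theorem 2.2]{BMS17}}]\label{thm:sub}
Let $x_1,x_2$ be bounded self-adjoint $n\times n$ matrices with entries in two free von Neumann subalgebras. Put $h_j(\omega)\coloneqq\bigl((\mathrm{id}\otimes\tau)[(\omega-x_j)^{-1}]\bigr)^{-1}-\omega$ for $\omega\in M_n(\CC)$ with $\Im\omega>0$. For $\eta>0$ there are $\omega_1,\omega_2\in M_n(\CC)$ with $\Im\omega_j\ge\eta$ such that
\[
\omega_1=\iu\eta+h_2(\omega_2),\qquad\omega_2=\iu\eta+h_1(\omega_1).
\]
They are obtained by iterating these equations from any starting point. The entrywise conditional expectation of $(\iu\eta-x_1-x_2)^{-1}$ onto the $j$th algebra is $(\omega_j-x_j)^{-1}$.
\end{theorem}

\section{Continuity of the convolution}\label{sec:cont}

The Fuglede--Kadison determinant is in general only upper semicontinuous. We obtain its continuity in our setting from the matrix model. The proof combines three known ideas: Gaussian regularization \cite{Sni02}, local perturbation of a Haar unitary \cite{RV14}, and subharmonicity along a complex rotation, used for GUE polynomials in \cite{CKMYZ}.

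\begin{lemma}\label{lem:net}
For every $\delta>0$ there is $\gamma>0$ with the following property. If $V,W\subseteq\CC^n$ are subspaces with $\dim V+\dim W\le(1-\delta)n$ and $U$ is a Haar unitary, then with probability at least $1-2^{-n}$ we have $\operatorname{dist}(Uv,W)\ge\gamma\|v\|$ for all $v\in V$.
\end{lemma}

\begin{proof}
For a unit vector $v$, the variable $\operatorname{dist}(Uv,W)^2$ has a beta law, and it is at most $x$ with probability at most $2^nx^{n-\dim W}$. The unit sphere of $V$ has a $\gamma$-net with at most $(3/\gamma)^{2\dim V}$ points. For $\gamma\le1/2$, the probability that some point of the net has $\operatorname{dist}(Uv,W)\le2\gamma$ is thus at most $72^n(2\gamma)^{2\delta n}$. Take $\gamma$ small.
\end{proof}

\begin{proposition}\label{prop:det}
Let $A=A_N$ and $B=B_N$ be Hermitian matrices with $\varrho[A]\to\mu\ne\delta_0$ and $\varrho[B]\to\nu\ne\delta_0$ along some sequence of sizes $N\to\infty$. Fix $z\in\CC\setminus\RR$, and for $g\in M_N(\CC)$ put
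\[
M(g)\coloneqq J(A)(AgB-zg)J(B),\qquad\ell(g)\coloneqq\frac1N\log|\det M(g)| .
\]
Then $L(z)>-\infty$, and $\ell(U)\to L(z)$ in probability for a Haar unitary $U$.
\end{proposition}

\begin{proof}
We may take $A$ and $B$ diagonal. The map $M$ is linear and $\|M(g)\|\le(1+|z|)\|g\|$. The positive constants $C,\gamma_j$ below do not depend on $N$.

\medskip\noindent
\textbf{Step 1.} We find $\rho,\gamma_1>0$ such that, with probability tending to $1$,
\begin{equation}\label{eq:step1}
\|M(U)v\|+\|Pv\|\ge2\gamma_1\|v\|\qquad\text{for all }v\in\CC^N,
\end{equation}
where $P$ is the spectral projection of $|B|$ for $[\rho,1/\rho]$.

Let $V_0,V_\infty$ be the spectral subspaces of $|B|$ for $[0,\rho_0)$ and $(1/\rho_0,\infty)$, and let $W_0,W_\infty$ be those of $|A|$. Since $\mu,\nu\neq\delta_0$, we can choose $\delta,\rho_0\in(0,1)$ so that, for large $N$, the spaces $V_0,W_0$ have dimension at most $(1-5\delta)N$ and $V_\infty,W_\infty$ have dimension at most $\delta N$. For $x\in V_\infty$ and $y\in V_0$ put
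\[
e(x,y)\coloneqq\|J(A)(AUx-zUy)\| .
\]
As $J(A)$ is bounded below on $W_\infty^\perp$, the vector $Uy$ is within $Ce(x,y)$ of $W_\infty+AUV_\infty+UV_\infty$. Given $U|_{V_\infty}$, this subspace is fixed, and $U$ is a Haar distributed isometry from $V_\infty^\perp$ onto $(UV_\infty)^\perp$. Lemma \ref{lem:net} gives $\|y\|\le Ce(x,y)$. It follows that $\|J(A)AUx\|\le Ce(x,y)$, so $Ux$ is within $Ce(x,y)$ of $W_0$. A second application of the lemma shows that, with probability tending to $1$,
\[
e(x,y)\ge\gamma_0(\|x\|+\|y\|)\qquad\text{for all }x\in V_\infty,\ y\in V_0 .
\]

Now take $\rho<\rho_0$. If $Pv=0$, write $v=v_0+v_\infty$ according to $|B|<\rho$ and $|B|>1/\rho$, and put $x\coloneqq BJ(B)v_\infty$ and $y\coloneqq J(B)v_0$. Then $\|x\|+\|y\|\ge\|v\|/2$, while $BJ(B)v_0$ and $J(B)v_\infty$ have norm at most $\rho\|v\|$. Hence
\[
\|M(U)v\|\ge\bigl(\gamma_0/2-(1+|z|)\rho\bigr)\|v\|\ge\gamma_0\|v\|/4
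\]
for small $\rho$. Since $M(U)$ is bounded, \eqref{eq:step1} follows.

\medskip\noindent
\textbf{Step 2.} Let $G$ be independent of $U$, with independent circular complex Gaussian entries of variance $1/N$. We bound $\EE_G\,\ell(U+\ee G)$ from below for fixed $U$ satisfying \eqref{eq:step1}. If $Q$ is a fixed matrix and $\Gamma$ is a circular complex Gaussian matrix, Jensen's formula for the polynomial $\zeta\mapsto\det(Q+\zeta\Gamma)$ gives
\begin{equation}\label{eq:jensen}
\EE\log|\det(Q+\Gamma)|\ge\max\{\log|\det Q|,\ \EE\log|\det\Gamma|\}.
\end{equation}

Let $\sigma_1,\dots,\sigma_N$ be the singular values of $M(U)$, and fix $0<d<\gamma_1$. Let $V$ and $W$ be spanned by the right and left singular vectors with $\sigma_i\le d$, and let $n\coloneqq\dim V=\dim W$. By \eqref{eq:step1}, $\|Pv\|\ge\gamma_1\|v\|$ on $V$.

The map $M$ multiplies the $(i,j)$ entry by $J(a_i)(a_ib_j-z)J(b_j)$, where $a_i,b_j$ are the diagonal entries of $A,B$. Since $z\notin\RR$, this factor has modulus at least some $\gamma_2$ whenever $\rho\le|b_j|\le1/\rho$. So $M(G)$ has the law of $\gamma_2P_WGP$ plus an independent circular Gaussian matrix, where $P_W$ projects onto $W$. By \eqref{eq:jensen} we may discard the second summand.

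The matrix $M(U)+\ee\gamma_2P_WGP$ maps $V$ into $W$, and its block from $V^\perp$ to $W^\perp$ is that of $M(U)$. We apply \eqref{eq:jensen} to its block from $V$ to $W$. The squared modulus of an $n\times n$ minor of $\sqrt NG$ is a product of independent gamma variables with parameters $j=1,\dots,n$, whose logarithms have means at least $\log(j/2)$. Therefore
\begin{equation}\label{eq:step2}
\EE_G\,\ell(U+\ee G)\ge\frac1N\sum_{\sigma_i>d}\log\sigma_i+\frac nN\log\Bigl(\gamma_3\ee\sqrt{n/N}\Bigr),
\end{equation}
with the convention $0\log0=0$.

Let $\sigma$ be the law of $|J(X)(XY-z)J(Y)|$. By asymptotic freeness \cite{Voi91}, the empirical law of the $\sigma_i$ converges to $\sigma$ in probability. If $\sigma(\{d\})=0$, the right side of \eqref{eq:step2} thus converges in probability to the finite number
\[
\Lambda^-(\ee,d)\coloneqq\int_{(d,\infty)}\log x\di\sigma(x)+\sigma([0,d])\log\Bigl(\gamma_3\ee\sqrt{\sigma([0,d])}\Bigr).
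\]

\medskip\noindent
\textbf{Step 3.} For $\eta>0$ put $\Lambda_\eta\coloneqq\eta+\int\log(x+\eta)\di\sigma(x)$, which decreases to $L(z)$ as $\eta\downarrow0$. Singular values are Lipschitz for the operator norm. So, with probability tending to $1$,
\begin{equation}\label{eq:upper}
\ell(g)\le\Lambda_\eta\qquad\text{whenever }(1+|z|)\|g-U\|\le\eta .
\end{equation}
Write the polar decomposition $U+\ee G=U'e^H$. The law of $U+\ee G$ is invariant under left multiplication by unitaries, so $U'$ is a Haar unitary independent of $H$. Thus $U'e^{\iu xH}$ is a Haar unitary for every real $x$. If $\ee=\ee(\eta)$ is small, $\|G\|\le3$ and \eqref{eq:upper} holds, then
\[
u(\zeta)\coloneqq\Lambda_\eta-\ell(U'e^{\iu\zeta H})
\]
is superharmonic and nonnegative for $|\zeta|\le2$. Harmonic measure in the lower half-disc gives $\int_{-1}^1u(x)\di x\le C_0u(-\iu)$ with an absolute constant $C_0$. Moreover $u(-\iu)=\Lambda_\eta-\ell(U+\ee G)$.

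We average over $G$ and use \eqref{eq:step2}. Omitting the event $\|G\|>3$ costs $o(1)$, because its probability tends to $0$ and $\ell(U+\ee G)\le C+\log(1+\|G\|)$. Markov's inequality then gives, for every $a>0$,
\[
\limsup_{N\to\infty}\mathbb P\bigl(\ell(U)<\Lambda_\eta-a\bigr)\le\frac{C_0}{a}\bigl(\Lambda_\eta-\Lambda^-(\ee,d)\bigr).
\]
If $L(z)=-\infty$, then \eqref{eq:upper} would give $\ell(U)\to-\infty$ in probability, contradicting this bound for large $a$. So $L(z)$ is finite. Hence $\sigma(\{0\})=0$, and $\Lambda^-(\ee,d)\to L(z)$ as $d\to0$. Let $d\to0$, take $a=(\Lambda_\eta-L(z))^{1/2}$, and let $\eta\to0$. Together with \eqref{eq:upper}, this proves the convergence.
\end{proof}

\begin{corollary}\label{cor:vague}
Let $\mu,\nu\ne\delta_0$.
\begin{enumerate}
\item For matrices as in Proposition \ref{prop:det}, $\varrho[AUBU^*]\to\mu\boxtimes\nu$ vaguely in probability.
\item The total mass of $\mu\boxtimes\nu$ is at most $1$. Its mass at $0$ is at least $1-s_*$, and its mass at $t\in\RR\setminus\{0\}$ is at least $\at(t)$.
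\item If $\mu_n\to\mu$ and $\nu_n\to\nu$ weakly, then $\mu_n\boxtimes\nu_n\to\mu\boxtimes\nu$ vaguely.
\end{enumerate}
\end{corollary}

\begin{proof}
If subharmonic functions bounded above by $\log(1+|z|)$ converge to $L$ almost everywhere, then they converge in $L^1_{\mathrm{loc}}$ by \cite[Theorem 4.1.9]{Hor90}. Their Laplacians then converge vaguely.

As a function of $z$, the quantity $\ell(U)$ has Laplacian $2\pi\varrho[AUBU^*]$. By Proposition \ref{prop:det} and Fubini's theorem, every subsequence has a further subsequence along which, almost surely, it converges to $L$ almost everywhere. This proves (1).

For (2), apply (1) to matrices in which given atoms $a$ and $b$ are eigenvalues of multiplicities at least $\lfloor N\mu(\{a\})\rfloor$ and $\lfloor N\nu(\{b\})\rfloor$. The rank of a product is at most the rank of each factor, and the product acts as $ab$ on the intersection of the two eigenspaces.

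For (3), fix $z\notin\RR$ and let $L_n$ be the potential of $(\mu_n,\nu_n)$. By Proposition \ref{prop:det} we can choose matrices of increasing sizes $N_n$ whose eigenvalue distributions are within L\'evy distance $1/n$ of $\mu_n$ and $\nu_n$, and for which $\mathbb P(|\ell(U)-L_n(z)|>1/n)<1/n$. Applying the proposition to this diagonal sequence gives $L_n(z)\to L(z)$.
\end{proof}

\section{Proof of the convolution formula}\label{sec:main}

Call a measure \emph{generic} if it has finite support in $\RR\setminus\{0\}$, all its atoms have mass less than $1/2$, and the integrals of $x$ and $1/x$ are nonzero. Generic measures are weakly dense in $\Prob(\RR)$. In Sections \ref{sec:radius}--\ref{sec:finite}, $\mu$ and $\nu$ are generic. Then $s_*=1$, the operators $X,Y$ are bounded and invertible, and $k_\mu,k_\nu$ are real rational functions of degree at least $2$.

\subsection{Monotonicity of the radius}\label{sec:radius}

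\begin{lemma}\label{lem:radius}
The function $r$ is a decreasing homeomorphism from $(0,1)$ onto $(0,\infty)$, and $r(s)/c$ is bounded away from $0$ and $\infty$.
\end{lemma}

\begin{proof}
The function $T=T_\mu(-s)$ is continuous and nonzero, and it solves the algebraic equation $T=k_\mu(-cT)$. So it is semialgebraic in $c$, and analytic outside a finite set. Let $\kappa\coloneqq-ck_\mu'(-cT)$ be the multiplier. Differentiation gives $(1-\kappa)\di\log T=\kappa\di\log c$. Hence $\kappa\ne1$ at the points of analyticity, and
\begin{equation}\label{eq:mono}
\frac{\mathrm d\log(\sqrt c\,|T|)}{\mathrm d\log c}=\Re\frac{1+\kappa}{2(1-\kappa)}=\frac{1-|\kappa|^2}{2|1-\kappa|^2}.
\end{equation}
If $T\notin\RR$ then $|\kappa|<1$, and if $T\in\RR$ then $0<\kappa\le1$. So \eqref{eq:mono} is positive. The same holds for $\nu$, and $r=(\sqrt c\,|T_\mu|)(\sqrt c\,|T_\nu|)$ is strictly increasing in $c$. By Heins' theorem, $T$ tends to $k_\mu(\infty)=\int x\di\mu$ as $c\to\infty$, and to $k_\mu(0)=(\int x^{-1}\di\mu)^{-1}$ as $c\to0$. Both limits are finite and nonzero.
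\end{proof}

We write $s(z)$ for the solution of $r(s)=|z|$, and set
\[
D\coloneqq\{r(s)e^{\iu\theta}:0<s<1,\ \theta_+(s)\le|\theta|\le\pi-\theta_-(s)\}.
\]
This set is closed in $\CC\setminus\{0\}$, and $D^\circ$ is open. The set $D\setminus D^\circ$ lies on four semialgebraic, hence locally rectifiable, curves. The inequalities defining $D$ are equivalent to
\begin{equation}\label{eq:triangle}
|\cos\theta+\cos\phi_\mu\cos\phi_\nu|\le\sin\phi_\mu\sin\phi_\nu .
\end{equation}

\subsection{Constructing self-maps of hyperbolic space}

Let $\HH\coloneqq\{(w,h):w\in\CC,\ h>0\}$, with the hyperbolic metric $(|\mathrm dw|^2+\mathrm dh^2)/h^2$. Let $\overline\HH\coloneqq\HH\cup\partial\HH$, where $\partial\HH=\CC\cup\{\infty\}$. We write $|p|$ for the Euclidean norm, and $z\cdot(w,h)\coloneqq(zw,|z|h)$. We also use the coordinates $(\langle p\rangle,\psi)$ defined by
\[
p=(x+\iu\rho\cos\psi,\ \rho\sin\psi),\qquad\langle p\rangle\coloneqq x+\iu\rho,\qquad\rho\ge0,\quad0\le\psi\le\pi .
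\]
For a bounded normal operator $Z$ and $(w,h)\in\HH$, define $K_Z(w,h)=(w',h')$ by
\begin{equation}\label{eq:K}
\tau\left[\frac{(w-Z,\ h)}{|w-Z|^2+h^2}\right]=\frac{(w-w',\ h+h')}{|w-w'|^2+(h+h')^2}.
\end{equation}
Clearly $K_{zZ}(z\cdot p)=z\cdot K_Z(p)$. For $Z=X$, the left side of \eqref{eq:K} equals $(\Re G-\iu\Im G\cos\psi,\,-\Im G\sin\psi)$ with $G=G_\mu(\langle p\rangle)$. Inverting in the unit sphere, we find that in the above coordinates
\begin{equation}\label{eq:Kcoord}
K_X\colon(\zeta,\psi)\longmapsto\bigl(\overline{k_\mu(\zeta)},\ \pi-\psi\bigr).
\end{equation}
The metric in these coordinates is $\bigl(|\mathrm d\zeta|^2/(\Im\zeta)^2+\mathrm d\psi^2\bigr)/\sin^2\psi$. By the Schwarz--Pick lemma, $K_X$ is a nonexpansive self-map of $\HH$. It extends continuously to $\overline\HH$, with boundary map $k_\mu$. The same applies to $Y^{-1}$. Hence, for $z\ne0$,
\[
f_z\coloneqq K_{zY^{-1}}\circ K_X
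\]
is nonexpansive on $\HH$ and continuous on $\overline\HH$. By \eqref{eq:kinv}, its boundary map is $w\mapsto z/k_\nu(z/k_\mu(w))$.

We use Wolff's horoball argument, which applies to nonexpansive maps \cite{Bea90}. For $q=(w,h)\in\HH$, put $\beta_p(q)\coloneqq|p-q|^2/h$ if $p\ne\infty$, and $\beta_\infty(q)\coloneqq1/h$. If $p\in\HH$ has height $h_p$, then
\begin{equation}\label{eq:cosh}
\beta_p(q)=2h_p\bigl(\cosh\operatorname{dist}(p,q)-1\bigr).
\end{equation}
Call $p\in\overline\HH$ a \emph{DW-point} of $f_z$ if $\beta_p\circ f_z\le\beta_p$ on $\HH$. We record three properties.
\begin{enumerate}[label=(\alph*)]
\item Fixed points in $\HH$ are DW-points. Conversely, every DW-point $p$ is fixed, as one sees by letting $q\to p$ vertically.
\item The defining inequality is preserved when the points converge in $\overline\HH$ and the maps converge pointwise. Indeed, $\beta_p/(1+|p|^2)\to\beta_\infty$ as $p\to\infty$.
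\item If $p_1\ne p_2$ are DW-points, then every $q$ on the geodesic between them is fixed. Indeed, the closed balls or horoballs $\{\beta_{p_j}\le\beta_{p_j}(q)\}$ meet only at $q$.
\end{enumerate}

For $p=(w,h)$ and $p'=(w',h')$ define
\[
\mm(p,p')\coloneqq\frac{w\,\overline{(w-w')}+h(h+h')}{|w-w'|^2+(h+h')^2}.
\]
This function extends continuously to $\overline\HH\times\overline\HH$ minus the diagonal of $\partial\HH$. On pairs of boundary points it equals $w/(w-w')$. Finally, put
\[
L_\eta(z)\coloneqq\tfrac12\tau\log\bigl(|X-zY^{-1}|^2+\eta^2\bigr),\qquad m_\eta(z)\coloneqq2z\,\partial_zL_\eta(z),\qquad\eta>0 .
\]
As $\eta\downarrow0$, the functions $L_\eta$ decrease to $L$ plus a constant.

\begin{lemma}\label{lem:limit}
Let $z_n\to z\ne0$ and $\eta_n\to0^+$. Along a subsequence, $m_{\eta_n}(z_n)=\mm(q_n,p_n')$, where $q_n$ converges to a DW-point $p$ of $f_z$ and $p'_n\to K_X(p)$.
\end{lemma}

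\begin{proof}
Write $Z\coloneqq zY^{-1}$ and
\[
\omega(w,h)\coloneqq\begin{pmatrix}\iu h&w\\\overline w&\iu h\end{pmatrix},\qquad
x_1\coloneqq\begin{pmatrix}0&X\\X&0\end{pmatrix},\qquad
x_2\coloneqq-\begin{pmatrix}0&Z\\Z^*&0\end{pmatrix}.
\]
We have $\omega(w,h)^{-1}=\omega(w,-h)/(|w|^2+h^2)$. So \eqref{eq:K} shows that $h_1(\omega(p))=\omega(-w',h')$ when $K_X(p)=(w',h')$, and that $h_2(\omega(-w',h'))=\omega(K_Z(w',h'))$ for every $(w',h')\in\HH$. The iteration in Theorem \ref{thm:sub} therefore preserves matrices of this form. Thus $\omega_1=\omega(p)$ and $\omega_2=\omega(-w',h')$, where $p$ and $p'=(w',h')$ lie in $\HH$ and satisfy
\[
p'=K_X(p)+(0,\eta),\qquad p=K_Z(p')+(0,\eta).
\]
Differentiating $L_\eta$ gives $m_\eta(z)=\tau(R_{21}Z)$, where $R\coloneqq(\iu\eta-x_1-x_2)^{-1}$. Taking the conditional expectation onto the algebra of $Y$, we obtain
\[
m_\eta(z)=\tau\left[\frac{Z(Z-w')^*}{|Z-w'|^2+h'^2}\right]
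=1-\tau\left[\frac{w'(w'-Z)^*+h'^2}{|w'-Z|^2+h'^2}\right]=\mm\bigl(K_Z(p'),p'\bigr),
\]
where the last equality is \eqref{eq:K} at the point $p'$.

Upward translation is nonexpansive. So $p$ is a fixed point of a nonexpansive map, and along $(z_n,\eta_n)$ these maps converge pointwise to $f_z$. The lemma follows from (b) and the compactness of $\overline\HH$.
\end{proof}

\subsection{Solving the fixed point equation}

The next lemma is where the $T$-transforms enter. A related separation of variables occurs in the heuristic treatment of $X+\iu Y$ by Jarosz and Nowak \cite{JN06}; see also \cite[Section 9]{HH22}.

\begin{lemma}\label{lem:solve}
\begin{enumerate}
\item If $z\notin\RR$, then $f_z$ has exactly one DW-point $p(z)$. It depends continuously on $z$, and it lies in $\partial\HH$ when $z\notin D$.
\item If $z\in D$, then $f_z$ has a DW-point $p$ with $\mm(p,K_X(p))=1-s(z)$. If $z$ is also real, $p$ can be chosen in $\partial\HH$.
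\end{enumerate}
\end{lemma}

\begin{proof}
First consider finite nonzero points of the special form
\begin{equation}\label{eq:special}
p'=(w',h'),\qquad p=(-cw',ch'),\qquad c>0 .
\end{equation}
Their $\psi$-coordinates add up to $\pi$, and $\langle p\rangle=-c\overline{\langle p'\rangle}$. The same is true of $z^{-1}\cdot p$ and $z^{-1}\cdot p'$. Put
\[
\zeta_1\coloneqq\langle p'\rangle,\qquad\zeta_2\coloneqq-\frac1{c\,\langle z^{-1}\cdot p'\rangle}.
\]
By \eqref{eq:Kcoord} and \eqref{eq:kinv},
\begin{equation}\label{eq:separate}
\begin{aligned}
K_X(p)=p'&\iff k_\mu(-c\zeta_1)=\zeta_1,\\
K_{zY^{-1}}(p')=p&\iff k_\nu(-c\zeta_2)=\zeta_2 .
\end{aligned}
\end{equation}
Write $z=|z|e^{\iu\theta}$ and $p'/|p'|=(u_1+\iu u_2,u_3)$. Then $\zeta_1=T_\mu(-s)$ and $\zeta_2=T_\nu(-s)$ hold if and only if
\begin{equation}\label{eq:vector}
|p'|=|T_\mu(-s)|,\quad|z|=r(s),\quad u_1=\cos\phi_\mu,\quad u_1\cos\theta+u_2\sin\theta=-\cos\phi_\nu .
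\end{equation}
The last two equations imply
\[
u_3^2\sin^2\theta=\sin^2\phi_\mu\sin^2\phi_\nu-(\cos\theta+\cos\phi_\mu\cos\phi_\nu)^2 .
\]
Comparing with \eqref{eq:triangle}, we see that \eqref{eq:vector} has a solution $(s,p')$ with $u_3\ge0$ exactly when $z\in D$. The solution is unique for nonreal $z$. For real $z$ we can take $u_3=0$.

\medskip\noindent
(1) Let $p=(w,h)\in\HH$ be a fixed point, and put $p'=(w',h')\coloneqq K_X(p)$. Applying \eqref{eq:Kcoord} to $X$ and to $Y^{-1}$ gives
\[
\Im\Bigl(\frac wh+\frac{w'}{h'}\Bigr)=0,\qquad\Im\Bigl[\frac1z\Bigl(\frac wh+\frac{w'}{h'}\Bigr)\Bigr]=0 .
\]
Since $z\notin\RR$, this forces $w/h+w'/h'=0$. So \eqref{eq:special} holds with $c=h/h'$. The points $\zeta_1,\zeta_2$ lie in $\CC^+$, and by \eqref{eq:separate} they equal $T_\mu(-s)$ and $T_\nu(-s)$. Thus $f_z$ has at most one fixed point in $\HH$, and none if $z\notin D$. A DW-point exists by Lemma \ref{lem:limit}. It is unique by (c) and continuous by (b).

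\medskip\noindent
(2) Take a solution of \eqref{eq:vector} and define $p$ by \eqref{eq:special}. By \eqref{eq:separate}, $p$ is fixed by $f_z$ and $p'=K_X(p)$. Also $\mm(p,p')=c/(1+c)=1-s$. It remains to show that $p$ is a DW-point when $p=(w,0)$.

By \eqref{eq:Kcoord}, $K_X$ multiplies the height of a point $q$ by $|\Im k_\mu(\langle q\rangle)|/\Im\langle q\rangle$. As $q\to p$, this factor tends to $1/c$ if $T_\mu(-s)\notin\RR$. Otherwise it tends to $|k_\mu'(-cT_\mu(-s))|$, which is at most $1/c$ because $T_\mu(-s)$ is a DW-point. Likewise, the factor for $K_{zY^{-1}}$ at $p'$ is either $c$ or $c^2|k_\nu'(-cT_\nu(-s))|\le c$. Hence, as $h\to0$, the point $f_z(w,h)$ tends to $p$ and has height at most $(1+o(1))h$. Insert $\operatorname{dist}(f_z(w,h),f_z(q))\le\operatorname{dist}((w,h),q)$ into \eqref{eq:cosh} and let $h\to0$. We obtain $\beta_p(f_z(q))\le\beta_p(q)$.
\end{proof}

\begin{proposition}\label{prop:m}
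The function $L$ is locally Lipschitz on $\CC\setminus\{0\}$ and of class $C^1$ on $\CC\setminus\RR$. The function $m\coloneqq2z\,\partial_zL$ on $\CC^+$ extends continuously to $(\CC^+\cup\RR)\setminus\{0\}$, and it has the following properties.
\begin{enumerate}
\item $m(z)=1-s(z)$ on $D\cap(\CC^+\cup\RR)$.
\item $m$ is holomorphic on $\CC^+\setminus D$.
\item $m(t)\in\{m_0(t),\overline{m_0(t)}\}$ for real $t\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $t\ne0$ be real, and let $p$ be a DW-point of $f_t$. By \eqref{eq:Kcoord}, $f_t$ is the map $(\zeta,\psi)\mapsto(l_t(k_\mu(\zeta)),\psi)$. If $\langle p\rangle\in\CC^+$, then it is a fixed point of $l_t\circ k_\mu$. Otherwise $p\in\RR\cup\{\infty\}$, and restriction to the half-plane $\psi=\pi/2$ shows that the horodiscs at $p$ are invariant. In both cases $\langle p\rangle=w_t$, and $k_\mu(w_t)=w_t'$ by the chain rule.

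Next, for no $z\ne0$ can a DW-point $p\in\partial\HH$ satisfy $K_X(p)=p$. The fixed points of $k_\mu$ are the atoms of $\mu$. So $p$ would be an atom of $\mu$, the point $p/z$ would be an atom of $\check\nu$, and $z$ would be real. All masses are less than $1/2$, so \eqref{eq:kboundary} would give $(l_z\circ k_\mu)'(p)>1$. This contradicts $p=w_z$.

Thus $\mm$ is continuous at every limit point in Lemma \ref{lem:limit}. It follows that $m_\eta$ stays locally bounded on $\CC\setminus\{0\}$ as $\eta\to0$, and that it converges locally uniformly on $\CC\setminus\RR$ to $\mm(p(z),K_X(p(z)))$. This proves the regularity of $L$. With Lemma \ref{lem:solve}, it also proves (1) for nonreal $z$.

For $z\in\CC^+\setminus D$, the point $w=p(z)\in\partial\HH$ is a continuous solution of the nontrivial algebraic equation $z/k_\nu(z/k_\mu(w))=w$. It is therefore a holomorphic map into the sphere. Since $m=w/(w-k_\mu(w))$ is finite, (2) follows.

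Finally, let $z\to t\in\RR\setminus\{0\}$ from $\CC^+$. By (b), every cluster value of $m$ equals $\mm(p,K_X(p))$ for a DW-point $p$ of $f_t$. If $p$ has coordinates $(w_t,\psi)$, substitution gives
\begin{equation}\label{eq:segment}
\mm(p,K_X(p))=\Re m_0(t)+\iu\cos\psi\,\Im m_0(t).
\end{equation}
For $p\in\partial\HH$ we can take $\cos\psi=\pm1$. If $t\in D$, Lemma \ref{lem:solve}(2) then shows that $m_0(t)=1-s(t)$. By \eqref{eq:segment}, this is the only cluster value. If $t\notin D$, then $p(z)\in\partial\HH$ for $z$ near $t$, so the cluster set is contained in $\{m_0(t),\overline{m_0(t)}\}$. Being connected, it is a single point. This gives the continuous extension, (3), and the rest of (1).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}: the case of generic measures}\label{sec:finite}

Since $XY$ is bounded and invertible, $\mu\boxtimes\nu$ is a probability measure with compact support in $\CC\setminus\{0\}$. Taking adjoints in $X-zY^{-1}$ gives $L(\overline z)=L(z)$. In polar coordinates, $m=r\partial_rL-\iu\partial_\theta L$.

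By Proposition \ref{prop:m}, $L$ is harmonic off $D\cup\RR$. On $D^\circ$ we have $\partial_\theta L=0$ and $r\partial_rL=1-s$, so the measure $\nabla^2L/2\pi$ is $\mathrm ds\di\theta/2\pi$ there. Since $\nabla L$ is continuous off $\RR$, the flux formula shows that discs of radius $\ee$ have mass $o(\ee)$, uniformly on compact subsets of $\CC\setminus\RR$. Hence the rectifiable curves containing $D\setminus D^\circ$ carry no mass off $\RR$. This proves \eqref{eq:complex}.

On $\RR\setminus\{0\}$, the measure is given by the jump of the normal derivative of $L$. By symmetry and positivity, its density is
\begin{equation}\label{eq:density}
-\frac{\Im m(t)}{\pi t}=\frac{|\Im m_0(t)|}{\pi|t|}.
\end{equation}
Let $-1<\lambda<0$, and let $\mathcal C$ be the curve $z(s)\coloneqq r(s)e^{\iu\theta_+(s)}$, oriented from $0$ to $\infty$. The function $m(z)z^{\lambda-1}$ is holomorphic between the positive half-line and $\mathcal C$, and continuous up to both. Near $0$ and $\infty$ we have $m(z)=z\tau((z-XY)^{-1})$, which is $O(|z|)$ and $O(1)$ respectively. Cauchy's theorem and integration by parts give
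\[
\int_0^\infty m(t)t^{\lambda-1}\di t=\int_{\mathcal C}(1-s)z^{\lambda-1}\di z=-\frac1\lambda\int_0^1z(s)^\lambda\di s .
\]
The boundary terms vanish by Lemma \ref{lem:radius}. Taking imaginary parts and using \eqref{eq:density}, we get
\[
\int_{(0,\infty)}t^\lambda\di(\mu\boxtimes\nu)(t)=\int_0^1r(s)^\lambda\,\frac{\sin(\lambda\theta_+(s))}{\pi\lambda}\di s .
\]
Both sides are holomorphic for $|\Re\lambda|<1$, again by Lemma \ref{lem:radius}. Setting $\lambda=\iu y$ proves \eqref{eq:mellin} for the positive half-line. Replacing $X$ by $-X$ changes $T_\mu$ into $-\overline{T_\mu}$ and exchanges $\theta_+$ with $\theta_-$. This proves the other case. \qed

\subsection{Proof of Theorem \ref{thm:main}: the general case}\label{sec:general}

Choose generic $\mu_n\to\mu$ and $\nu_n\to\nu$, with associated functions $r_n$ and $\theta_{\pm,n}$. By Proposition \ref{prop:T}, $r_n\to r$ and $\theta_{\pm,n}\to\theta_\pm$ on $(0,s_*)$, while $r_n\to0$ on $[s_*,1)$. By dominated convergence, the nonreal parts of $\mu_n\boxtimes\nu_n$ converge vaguely on $\CC\setminus\{0\}$ to the measure on the right of \eqref{eq:complex}. That measure gives no mass to $\RR$, whereas any limit of the real parts is carried by $\RR$. So Corollary \ref{cor:vague}(3) yields \eqref{eq:complex}, and also
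\begin{equation}\label{eq:realconv}
(\mu_n\boxtimes\nu_n)|_\RR\longrightarrow(\mu\boxtimes\nu)|_\RR\qquad\text{vaguely on }\RR\setminus\{0\}.
\end{equation}

Integrate \eqref{eq:mellin} for $(\mu_n,\nu_n)$ against a function $g\in C_c(\RR)$ of $y$. By the Riemann--Lebesgue lemma, $\int g(y)|t|^{\iu y}\di y$ vanishes as $|t|$ tends to $0$ or $\infty$. So the left side converges by \eqref{eq:realconv}. The right side is $\int_0^1\Psi(r_n,\theta_{\pm,n})\di s$, where
\[
\Psi(r,\theta)\coloneqq\int_\RR g(y)\,r^{\iu y}\,\frac{\sinh(y\theta)}{\pi y}\di y .
\]
With $\Psi(0,\theta)\coloneqq0$, this function is bounded and continuous on $[0,\infty)\times[0,\pi]$. So the right side converges to $\int_0^{s_*}\Psi(r,\theta_\pm)\di s$. Both sides of \eqref{eq:mellin} are continuous in $y$, and $g$ is arbitrary, so \eqref{eq:mellin} holds.

Taking $f=1$ and $y=0$, and using $\theta_++\theta_-\le\pi$, we find that $\CC\setminus\{0\}$ has mass $s_*$. By Corollary \ref{cor:vague}(2), the mass at $0$ is then $1-s_*$ and the total mass is $1$. Consequently, the vague limits in Corollary \ref{cor:vague} are weak limits. \qed

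\section{Regularity: proof of Theorem \ref{thm:reg}}\label{sec:reg}

In this section $\mu$ and $\nu$ are nondegenerate. For real $t\ne0$ define the inertia index
\[
I(t)\coloneqq(\mathrm{Tr}\otimes\tau)\bigl(1_{(0,\infty)}(H_t)\bigr),\qquad
H_t\coloneqq\begin{pmatrix}X&\sqrt{|t|}\\\sqrt{|t|}&\operatorname{sgn}(t)Y\end{pmatrix}.
\]
Eliminating one component shows that $\ker H_t$ and $\ker(XY-t)$ have the same von Neumann dimension. Choose a real $\xi$ for which $X-\xi$ and $t-\xi Y$ are injective. Then
\begin{equation}\label{eq:mobius}
(X-\xi)^{-1}(t-XY)(t-\xi Y)^{-1}=(X-\xi)^{-1}-Y(t-\xi Y)^{-1}.
\end{equation}
By \cite[Theorem 7.4]{BV98}, the kernel of the difference of two free self-adjoint operators with laws $\lambda_1,\lambda_2$ has dimension $\max_x(\lambda_1(\{x\})+\lambda_2(\{x\})-1)_+$. Hence $\dim\ker H_t=\at(t)$. As $H_{t'}-H_t\to0$ in norm when $t'\to t$, we obtain
\begin{equation}\label{eq:jump}
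I(t)\le\liminf_{t'\to t}I(t')\le\limsup_{t'\to t}I(t')\le I(t)+\at(t).
\end{equation}

\begin{lemma}\label{lem:exc}
Let $t\in\RR\setminus\{0\}$.
\begin{enumerate}
\item If $l_t\circ k_\mu\ne\mathrm{id}$ and $w_t=w_t'$, then $t\in E$ and $w_t\in\RR\setminus\{0\}$.
\item If $l_t\circ k_\mu=\mathrm{id}$, then $t\in E$ and $(\mu\boxtimes\nu)(\{t\})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The common value $a$ lies in $\RR\cup\{\infty\}$. By the chain rule, $k_\mu$ has a finite angular derivative at $a$, the map $l_t$ has one at $k_\mu(a)$, and their product is at most $1$. Then $k_\mu(a)$ is the DW-point of $k_\mu\circ l_t$, so $k_\mu(a)=a=l_t(a)$. The first limit in \eqref{eq:kboundary} excludes $a=\infty$, and the same limit for $\nu$ excludes $a=0$. With $b\coloneqq t/a$, the second limit gives
\[
\Bigl(\frac1{\mu(\{a\})}-1\Bigr)\Bigl(\frac1{\nu(\{b\})}-1\Bigr)\le1,\qquad\text{that is,}\qquad\mu(\{a\})+\nu(\{b\})\ge1 .
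\]

(2) Both maps are M\"obius by the Schwarz--Pick lemma, so $\mu$ and $\nu$ are two-point measures. Each atom $a$ of $\mu$ is fixed by $k_\mu$, hence by $l_t$. The calculation above gives $a\ne0$ and $\mu(\{a\})+\nu(\{t/a\})=1$. Thus $t\in E$ and $\at(t)=0$. The right side of \eqref{eq:mobius} is a difference of free two-valued variables. Its law has an algebraic Cauchy transform and no atom at $0$, so it integrates $\log|x|$. Therefore $L(t)>-\infty$, which excludes an atom at $t$.
\end{proof}

\begin{proposition}\label{prop:inertia}
On $\RR\setminus\{0\}$, the distributional derivative $\mathrm dI$ is a signed measure, and its total variation is $|\mathrm dI|=\mu\boxtimes\nu$. Off $E$ it has the continuous density $\Im m_0(t)/(\pi t)$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Suppose that $\mu,\nu$ are generic, and put $Z\coloneqq tY^{-1}$. By Schur complementation and the law of inertia, $I(t)-\tau(1_{(0,\infty)}(X-Z))$ is constant on each half-line. Apply Theorem \ref{thm:sub} with $n=1$ to $X$ and $-Z$, and write $w=\omega_1$ and $w'=-\omega_2$. Then $w=l_t(w')+\iu\eta$ and $w'=k_\mu(w)-\iu\eta$. By Heins' theorem, $(w,w')\to(w_t,w_t')$ as $\eta\to0$, locally uniformly in $t$. Since $E$ is empty,
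\[
t\,\partial_t\,\tau\log(\iu\eta-X+Z)=\tau\bigl(Z(Z-w')^{-1}\bigr)=\frac{l_t(w')}{l_t(w')-w'}\longrightarrow m_0(t)
\]
locally uniformly. The imaginary part of $\tau\log(\iu\eta-X+Z)$ tends to $\pi\tau(1_{(0,\infty)}(X-Z))$, because $X-Z$ has no kernel. Thus $I'(t)=\Im m_0(t)/(\pi t)$, and the claim follows from \eqref{eq:density}.

\medskip\noindent
\textbf{Step 2.} In general, take generic approximations as in Section \ref{sec:general}, with associated functions $I_n$ and $m_{0,n}$. Realizing the variables as quantile functions of two free uniform variables, we can make them converge in measure. So $I_n(t)\to I(t)$ whenever $\at(t)=0$. By Step 1 and \eqref{eq:realconv}, $\mathrm dI_n\to\mathrm dI$ vaguely and $|\mathrm dI|\le\mu\boxtimes\nu$ on $\RR\setminus\{0\}$. We must show that no cancellation occurs in this limit.

The finitely many points in Lemma \ref{lem:exc}(2) carry no mass. Let $t_0\ne0$ be any other point. By Heins' theorem, the pair of DW-points is jointly continuous in the two measures and in $t$ near $(\mu,\nu,t_0)$.

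If $w_{t_0}\ne w'_{t_0}$, then $m_{0,n}\to m_0$ uniformly near $t_0$. There $\mathrm dI$ and $\mu\boxtimes\nu$ have the densities $\Im m_0/(\pi t)$ and $|\Im m_0|/(\pi|t|)$. This case includes every $t_0\notin E$.

If $w_{t_0}=w'_{t_0}=a$, then $a\in\RR\setminus\{0\}$. For distinct $w,w'$ near $a$ with $\Im w\ge0\ge\Im w'$, the number
\[
\Im\frac{w}{w-w'}=-\frac{\Im w\,\Re w'-\Re w\,\Im w'}{|w-w'|^2}
\]
is zero or has the sign of $-a$. So, on a fixed neighborhood of $t_0$ and for all large $n$, we have $|\mathrm dI_n|=\pm\,\mathrm dI_n$ with a fixed sign. In the limit, $\mu\boxtimes\nu=\pm\,\mathrm dI$ there.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:reg}}]
(1) The upper bound follows from Proposition \ref{prop:inertia} and \eqref{eq:jump}. The lower bound is Corollary \ref{cor:vague}(2).

(2) The formula is part of Proposition \ref{prop:inertia}. If $\Im m_0(t)\ne0$, then one of $w_t,w_t'$ is an interior fixed point. Hence both are, and $w_t'=k_\mu(w_t)$. The multiplier differs from $1$, so the implicit function theorem gives analyticity.

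(3) The arcs in \eqref{eq:complex} are nonempty exactly on the open set $\Sigma$ of those $s$ for which both transforms are nonreal. On $\Sigma$ the transforms are interior fixed points. So they are analytic in $s$ and satisfy \eqref{eq:mono}. At least one of the two multipliers has modulus less than $1$, whence $r'<0$ on $\Sigma$. Also $r=\lim r_n$ is nonincreasing on $(0,s_*)$, so it is injective on $\Sigma$. A change of variables in \eqref{eq:complex} gives the density.
\end{proof}

\section{Real eigenvalues: proof of Theorem \ref{thm:matrix}}\label{sec:matrix}

We use the classical fact that the inertia of a Hermitian pencil can change only at a real eigenvalue (see \cite{GLR05}). Proposition \ref{prop:inertia} shows that the resulting lower bound is sharp in the limit.

\begin{lemma}\label{lem:lower}
Let $A_N,B_N$ be Hermitian matrices. Suppose that, for every positive integer $R$, their truncations by $x\mapsto\max\{-R,\min\{x,R\}\}$ converge in joint distribution to those of $X,Y$. Then, for every nonnegative $f\in C_c(\RR\setminus\{0\})$,
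\[
\liminf_{N\to\infty}\int f\di\varrho^\RR[A_NB_N]\ge\int_\RR f\di(\mu\boxtimes\nu).
\]
\end{lemma}

\begin{proof}
Form the block matrix $H_{t,N}$ from $A_N$ and $B_N$, and let $NI_N(t)$ be the number of its positive eigenvalues. On $\RR\setminus\{0\}$, the function $I_N$ is locally constant away from the eigenvalues of $A_NB_N$. Its jump at an eigenvalue $t$ is at most $N^{-1}\dim\ker(A_NB_N-t)$ in absolute value. So $|\mathrm dI_N|\le\varrho^\RR[A_NB_N]$.

Truncation at a large $R$ changes $H_{t,N}$ by a matrix of small normalized rank. By the rank inequality, the eigenvalue distribution of $H_{t,N}$ converges to the law of $H_t$. Hence $I_N(t)\to I(t)$ for $t\notin E$. The lemma follows from lower semicontinuity of the total variation and Proposition \ref{prop:inertia}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:matrix}}]
(1) The weak convergence of $\varrho[Z_N]$ follows from Corollary \ref{cor:vague}(1) and Theorem \ref{thm:main}. Passing to subsequences, we may assume that it holds almost surely. By asymptotic freeness we may assume the same for the hypothesis of Lemma \ref{lem:lower}, applied to $A_N$ and $U_NB_NU_N^*$. Every weak limit point of $\varrho^\RR[Z_N]$ is carried by $\RR$ and dominated by $\mu\boxtimes\nu$. By the lemma it equals $\mu\boxtimes\nu$ on $\RR\setminus\{0\}$. If $s_*=1$, there is no mass at $0$, so the total masses converge to \eqref{eq:fraction}.

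(2) Let $\varrho$ be a weak limit point of $\varrho[A_NB_N]$. Put $v(z)\coloneqq\int\log|z-w|\di\varrho(w)$ and $u(z)\coloneqq\log\Delta(XY-z)$. Upper semicontinuity of the determinant gives $v\le u$ almost everywhere, hence everywhere by subharmonicity. Convergence of the moments of $A_NB_N$ gives $v=u$ for large $|z|$.

By Lemma \ref{lem:lower}, $\varrho\ge\mu\boxtimes\nu$ on $\RR\setminus\{0\}$. The same inequality holds at $0$. Indeed, $v\le u$, and the mass at $0$ is the limit as $\ee\to0$ of the mean of the potential on $|z|=\ee$ divided by $\log\ee$. Thus $\varrho\ge\mu\boxtimes\nu$ on $\Omega$. So $u-v$ agrees almost everywhere on $\Omega$ with a nonnegative superharmonic function that vanishes on an open set. By the minimum principle it vanishes on $\Omega$, and $\varrho=\mu\boxtimes\nu$ there. The statement on real eigenvalues follows as in (1).
\end{proof}

\section{Stable laws and further examples}\label{sec:ex}

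\begin{proof}[\textbf{Proof of Corollary \ref{cor:stable}}]
By \cite[Section 5.3]{AHK},
\[
T_{\mathbf f_{\alpha,\rho}}(-s)=e^{\iu\pi(1-\rho)}s^{1-1/\alpha},\qquad
T_{\mathbf b_{\alpha,\rho}}(-s)=e^{\iu\pi(1-\rho)}c^{1/\alpha-1}.
\]
For the product, we therefore have $\theta_+=\pi\rho_+$ and $\theta_-=\pi(1-\rho_-)$. The radius $r(s)$ equals $c|T_{\mathbf f_{\alpha,\rho_\pm}}(-s)|$ in the free case and $c|T_{\mathbf b_{\alpha,\rho_\pm}}(-s)|$ in the Boolean case. Formula \eqref{eq:complex} gives the nonreal part. Comparing \eqref{eq:mellin} with Corollary \ref{cor:inv} gives the two real parts.
\end{proof}

\begin{example}\label{ex:FR}
Let $\mu$ be the standard semicircle law, so that $T_\mu(-s)=\iu\sqrt s$, and let $\nu\coloneqq\frac{1+b}2\delta_1+\frac{1-b}2\delta_{-1}$ with $0<b<1$. Then $k_\nu(w)=(bw+1)/(w+b)$, and $T_\nu(-s)$ solves
\[
cT^2-b(1+c)T+1=0 .
\]
It is nonreal exactly when $4s(1-s)>b^2$. In that range, $r(s)=\sqrt{1-s}$ and $\cos\phi_\nu=b/(2\sqrt{s(1-s)})$. By \eqref{eq:complex}, the nonreal part has constant density $1/\pi$ on
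\[
\bigl\{z:|z|<1,\ 2|\Im z|\sqrt{1-|z|^2}>b\bigr\}.
\]
Since $\phi_\nu\le\pi/2$ everywhere, Corollaries \ref{cor:inv} and \ref{cor:real} give $(\mu\boxtimes\nu)(\RR)=1-2\nu(\{-1\})=b$. These are the formulas found in \cite{FR22}.

The region consists of two convex sets at positive distance from $\RR$, so $\RR\subseteq\Omega$. Let $A_N$ be a real or complex Wigner matrix, with bounded entries before the standard normalization, and let $B_N$ be a diagonal sign matrix with $\varrho[B_N]\to\nu$. Almost surely this pair is bounded and asymptotically free \cite{AGZ10}. By Theorem \ref{thm:matrix}(2), the proportion of real eigenvalues of $A_NB_N$ tends to $b$. Their limiting distribution is given by \eqref{eq:mellin}, whatever the law of the entries.
\end{example}

\begin{example}\label{ex:real}
Let $\mu\coloneqq\frac1{10}\delta_{-9}+\frac9{10}\delta_1$ and $\nu\coloneqq\frac1{10}\delta_{-1/9}+\frac9{10}\delta_1$. Their $T$-transforms solve $cT^2-8T+9=0$ and $9cT^2-8cT+1=0$. The first is nonreal only for $s<9/25$, and the second only for $s>16/25$. By Corollary \ref{cor:real}, $\mu\boxtimes\nu$ is carried by $\RR$, although both factors are indefinite.
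\end{example}

\begin{thebibliography}{CKMYZ}

\bibitem[AGZ10]{AGZ10} G. W. Anderson, A. Guionnet and O. Zeitouni. \emph{An Introduction to Random Matrices}. Cambridge University Press, 2010.

\bibitem[AHK25]{AHK} O. Arizmendi, T. Hasebe and Y. Kitagawa. Free multiplicative convolution with an arbitrary measure on the real line. arXiv:2503.14992.

\bibitem[Bea90]{Bea90} A. F. Beardon. Iteration of contractions and analytic maps. \emph{J. London Math. Soc. (2)} 41 (1990), 141--150.

\bibitem[BMS17]{BMS17} S. T. Belinschi, T. Mai and R. Speicher. Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem. \emph{J. Reine Angew. Math.} 732 (2017), 21--53.

\bibitem[B\'SS18]{BSS18} S. T. Belinschi, P. \'Sniady and R. Speicher. Eigenvalues of non-Hermitian random matrices and Brown measure of non-normal operators: Hermitian reduction and linearization method. \emph{Linear Algebra Appl.} 537 (2018), 48--83.

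\bibitem[BV93]{BV93} H. Bercovici and D. Voiculescu. Free convolution of measures with unbounded support. \emph{Indiana Univ. Math. J.} 42 (1993), 733--773.

\bibitem[BV98]{BV98} H. Bercovici and D. Voiculescu. Regularity questions for free convolution. \emph{Oper. Theory Adv. Appl.} 104 (1998), 37--47.

\bibitem[BL01]{BL01} P. Biane and F. Lehner. Computation of some examples of Brown's spectral measure in free probability. \emph{Colloq. Math.} 90 (2001), 181--211.

\bibitem[BCD20]{BCD20} F. Bracci, M. D. Contreras and S. D\'iaz-Madrigal. \emph{Continuous Semigroups of Holomorphic Self-maps of the Unit Disc}. Springer, 2020.

\bibitem[Bro86]{Bro86} L. G. Brown. Lidskii's theorem in the type II case. \emph{Geometric Methods in Operator Algebras (Kyoto, 1983)}. Longman, 1986, 1--35.

\bibitem[BJN11]{BJN11} Z. Burda, R. A. Janik and M. A. Nowak. Multiplication law and $S$ transform for non-Hermitian random matrices. \emph{Phys. Rev. E} 84 (2011), 061125.

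\bibitem[CKMYZ26]{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan and P. Zhong. Brown measures and spectral convergence for arbitrary GUE polynomials. arXiv:2611.12785.

\bibitem[FR21]{FR22} J. Feinberg and R. Riser. Pseudo-Hermitian random matrix models: general formalism. arXiv:2109.09221.

\bibitem[GLR05]{GLR05} I. Gohberg, P. Lancaster and L. Rodman. \emph{Indefinite Linear Algebra and Applications}. Birkh\"auser, 2005.

\bibitem[GJJN03]{GJJN03} E. Gudowska-Nowak, R. A. Janik, J. Jurkiewicz and M. A. Nowak. Infinite products of large random matrices and matrix-valued diffusion. arXiv:math-ph/0304032.

\bibitem[HL00]{HL00} U. Haagerup and F. Larsen. Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras. \emph{J. Funct. Anal.} 176 (2000), 331--367.

\bibitem[HM13]{HM13} U. Haagerup and S. M\"oller. The law of large numbers for the free multiplicative convolution. \emph{Operator Algebra and Dynamics}. Springer, 2013, 157--186.

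\bibitem[HS07]{HS07} U. Haagerup and H. Schultz. Brown measures of unbounded operators affiliated with a finite von Neumann algebra. \emph{Math. Scand.} 100 (2007), 209--263.

\bibitem[HH20]{HH22} B. C. Hall and C.-W. Ho. The Brown measure of the sum of a self-adjoint element and an imaginary multiple of a semicircular element. arXiv:2006.07168.

\bibitem[Hei41]{Hei41} M. H. Heins. On the iteration of functions which are analytic and single-valued in a given multiply-connected region. \emph{Amer. J. Math.} 63 (1941), 461--480.

\bibitem[H\"or90]{Hor90} L. H\"ormander. \emph{The Analysis of Linear Partial Differential Operators I}. 2nd ed. Springer, 1990.

\bibitem[JN06]{JN06} A. Jarosz and M. A. Nowak. Random Hermitian versus random non-Hermitian operators---unexpected links. \emph{J. Phys. A} 39 (2006), 10107--10122.

\bibitem[RV14]{RV14} M. Rudelson and R. Vershynin. Invertibility of random matrices: unitary and orthogonal perturbations. \emph{J. Amer. Math. Soc.} 27 (2014), 293--338.

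\bibitem[\'Sni02]{Sni02} P. \'Sniady. Random regularization of Brown spectral measure. \emph{J. Funct. Anal.} 193 (2002), 291--313.

\bibitem[Voi87]{Voi87} D. Voiculescu. Multiplication of certain non-commuting random variables. \emph{J. Operator Theory} 18 (1987), 223--235.

\bibitem[Voi91]{Voi91} D. Voiculescu. Limit laws for random matrices and free products. \emph{Invent. Math.} 104 (1991), 201--220.

\bibitem[Voi00]{Voi00} D. Voiculescu. The coalgebra of the free difference quotient and free probability. \emph{Int. Math. Res. Not.} 2000, no. 2, 79--106.

\end{thebibliography}
\end{document}
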